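\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Gibbs dynamics for the 3D Klein--Gordon--Schr\"odinger system]{Global well-posedness and invariance of the Gibbs measure for the 3D Klein--Gordon--Schr\"odinger system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Klein--Gordon--Schr\"odinger system on the three-dimensional torus is solved for data at thermal equilibrium. Such data belong to $H^s\times H^s\times H^{s-1}$ only for $s<-\frac12$. Almost sure local well-posedness holds for every value of the coupling constant. For weak coupling the Gibbs measure is known to exist and to be singular with respect to the underlying Gaussian measure. In this case we prove that the smooth solutions with truncated data converge almost surely on every bounded time interval, and that the limiting flow preserves the Gibbs measure. The proof regards the charge density as a random function of the Klein--Gordon potential and shows, by a covering argument, that this function is Lipschitz continuous.
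\end{abstract}
\maketitle

\section{Introduction and main results}

The subject of this paper is the Klein--Gordon--Schr\"odinger system
\begin{align}
i\partial_tu+\Delta u&=\lambda nu,\label{S}\\
\partial_t^2n+(1-\Delta)n&=-\lambda(|u|^2-c_*)\label{KG}
\end{align}
on $\T^3=(\R/2\pi\Z)^3$, with data $(u,n,\partial_tn)(0)=(u_0,n_0,n_1)$. The nucleon field $u$ is complex, the meson field $n$ is real, and $\lambda\in\R$ is the Yukawa coupling constant. The constant $c_*$ will serve as a renormalization. For smooth solutions it can be removed by adding a constant to $n$ and rotating the phase of $u$. The system conserves the charge $\|u\|_{L^2}^2$ and the energy
$$
H=\int|\nabla u|^2+\tfrac12\big(|\partial_tn|^2+|\nabla n|^2+n^2\big)+\lambda n(|u|^2-c_*)\,dx .
$$
It is classical that these conservation laws and an $L^2$ estimate for $\partial_tu$ give global smooth solutions for smooth data.

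On $\R^3$, Pecher \cite{P} proved local well-posedness in $H^s\times H^\sigma\times H^{\sigma-1}$ in a range which extends down to $s>-\frac14$, $\sigma>-\frac12$, and showed that the flow map is not $C^2$ if $s<-\frac14$ or $\sigma<-\frac12$. Global results for finite charge are due to Colliander, Holmer and Tzirakis \cite{CHT} and Pecher \cite{P1}. See Borges and Chan \cite{BC} for the scattering of small radial solutions.

The states of thermal equilibrium are rougher than both of Pecher's thresholds. They are described by the Gibbs measure, formally $e^{-H}$ times a function of the charge, under which $u$ and $n$ have regularity $-\frac12-$. Bourgain \cite{B2} proved the invariance of the corresponding measure for the Zakharov system on $\T$. Seong \cite{S1} did so for a family of systems on $\T^2$ which contains \eqref{S},\eqref{KG}. On $\T^3$, Seong \cite{S2} showed that the Gibbs measure with a cutoff in the renormalized charge exists for small $|\lambda|$, that it is then singular with respect to the Gaussian measure, and that it does not exist for large $|\lambda|$. Oh, Okamoto and Tolomeo \cite{OOT} had found such a phase transition for the focusing Hartree interaction of Coulomb type.

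On $\T^3$, invariant Gibbs dynamics are known for Hartree equations by work of Bourgain \cite{B4} and Deng, Nahmod and Yue \cite{DNY2}, where the measure is absolutely continuous. Singular measures have been treated for wave equations, see \cite{Br,BDNY}. For the system \eqref{S},\eqref{KG} the following questions have, to our knowledge, remained open.

\smallskip
\noindent(a) Do smooth solutions converge to a limit as their data approach typical equilibrium data?\\
(b) Does this hold for all times?\\
(c) Is the Gibbs measure invariant?
\smallskip

We answer (a) for every $\lambda$, and (b) and (c) for weak coupling.

The torus carries normalized Lebesgue measure, $e_k=e^{ik\cdot x}$, and $N\ge1$ is dyadic. Let $\Pi_N$ be the projection onto $|k|\le N$, with $\Pi_\infty=1$. Let $P_N=\Pi_N-\Pi_{N/2}$, with $P_1=\Pi_1$, and let $S_N\subset\Z^3$ be the corresponding set of frequencies. Fix $s<-\frac12$ and put $\mathcal X=H^s\times H^s\times H^{s-1}$. We denote by $\mu$ the law on $\mathcal X$ of
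\begin{equation}\label{data}
u_0=\sum_k\frac{g_k}{\jb k}e_k,\qquad \varphi_0=\sum_k\frac{h_k}{\jb k}e_k,\qquad \varphi_1=\sum_kh_k'e_k .
\end{equation}
Here $g_k,h_k,h_k'$ are standard complex Gaussians (real for $h_0,h_0'$), independent except for $h_{-k}=\overline{h_k}$, $h'_{-k}=\overline{h_k'}$. Expectations refer to $\mu$. Put $G=(1-\Delta)^{-1}$ and
$$
c_N=\sum_{|k|\le N}\jb k^{-2},\qquad \rho_N(u)=|\Pi_Nu|^2-c_N,\qquad m_N(u)=\int\rho_N(u)\,dx .
$$
We use the following standard consequences of hypercontractivity and of
\begin{equation}\label{conv}
\sum_k\jb k^{-2}\jb{k+q}^{-2}\sim\jb q^{-1}.
\end{equation}
For every $\eta>0$, the sequences $\Pi_Nu_0$, $\rho_N(u_0)$ and $\varphi_0\Pi_Nu_0$ converge in $C^{-\frac12-\eta}$, $C^{-1-\eta}$ and $H^{-1-\eta}$, respectively, almost surely and in every $L^p(\mu)$, $p<\infty$. We write $\rho=\lim\rho_N$ and $m=\lim m_N$.

Given data in $\mathcal X$, the \emph{smooth approximations} $(u_N,n_N)$ are the solutions of \eqref{S},\eqref{KG} with $c_*=c_N$ and data $\Pi_N(u_0,n_0,n_1)$. The equations themselves are not truncated.

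\begin{theorem}\label{T1}
Let $\lambda\in\R$. For $\mu$-almost every $(u_0,\varphi_0,\varphi_1)$ the following holds. Let $(w_0,w_1)\in H^{\frac{11}{20}}\times H^{-\frac9{20}}$ be real and let $(n_0,n_1)=(\varphi_0+w_0,\varphi_1+w_1)$. Then there is $T>0$ such that the smooth approximations $(u_N,n_N,\partial_tn_N)$ converge in $C^0([-T,T],\mathcal X)$. With $\theta(t)=\lambda\int_0^t\int n\,dx\,dt'$, the limit satisfies
\begin{gather*}
e^{i\theta(t)}u-e^{it\Delta}u_0\in C^0([-T,T],H^{-\frac1{100}}),\\
n-\cos(t\jb\nabla)n_0-\jb\nabla^{-1}\sin(t\jb\nabla)n_1\in C^0([-T,T],H^{\frac{11}{20}}).
\end{gather*}
\end{theorem}

The exceptional set does not depend on $(w_0,w_1)$. The limit is determined by the closed equation \eqref{fix} below, whose solution is unique.

To define the Gibbs measure, complete the square in $n$ in the energy. This leads to
\begin{gather*}
\mathcal Q_N(u)=\|\rho_N(u)\|_{H^{-1}}^2-\E\|\rho_N(u_0)\|_{H^{-1}}^2,\qquad
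\mathcal F_N=\tfrac{\lambda^2}2\mathcal Q_N-|m_N|^3,\\
\Theta_N(u,\varphi_0,\varphi_1)=(u,\varphi_0-\lambda G\rho_N(u),\varphi_1).
\end{gather*}
Let $\Theta$ be defined in the same way with $\rho$. The next statement is a variant of the constructions in \cite{OOT,S2}. We include a short proof of the form in which we need it.

\begin{prop}\label{measure}
There is $\lambda_0>0$ such that for $|\lambda|\le\lambda_0$ the functions $e^{\mathcal F_N}$ are bounded in $L^2(\mu)$ and converge in $L^1(\mu)$ to a positive function $e^{\mathcal F}$.
\end{prop}

Let $\tilde\nu_N$ and $\tilde\nu$ be the probability measures proportional to $e^{\mathcal F_N}\mu$ and $e^{\mathcal F}\mu$. The \emph{Gibbs measure} is $\nu=\Theta_*\tilde\nu$, and $\nu_N=(\Theta_N)_*\tilde\nu_N$ is its truncation. The shift $G\rho(u)$ just fails to lie in the Cameron--Martin space $H^1$, which is the source of the singularity mentioned above.

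\begin{theorem}\label{T2}
Let $|\lambda|\le\lambda_0$. For $\nu$-almost every $x=(u_0,n_0,n_1)$ the smooth approximations converge in $C^0([-T,T],\mathcal X)$ for every $T>0$. The limit $\Phi(t)x=(u,n,\partial_tn)(t)$ has the regularity stated in Theorem \ref{T1} for every $T$.
\end{theorem}

\begin{theorem}\label{T3}
Let $|\lambda|\le\lambda_0$. Every $\Phi(t)$ preserves $\nu$. For all $t,t'\in\R$ we have $\Phi(t+t')=\Phi(t)\Phi(t')$ and $m(u(t))=m(u_0)$ almost surely. Almost surely, $(u,n)$ solves the integral form of \eqref{S},\eqref{KG}, where the products
$$
nu:=\lim_{N\to\infty}n\,\Pi_Nu,\qquad |u|^2-c_*:=\rho(u)
$$
exist for almost every $t$ and belong to $L^1_{loc}(\R,H^{-2})$.
\end{theorem}

Since $m$ is conserved, the weight $e^{-|m|^3}$ may be replaced by a cutoff $\one_{\{|m|\le K\}}$ as in \cite{S2}. By \cite{S2}, some restriction on $\lambda$ is necessary for the measure to exist. We do not determine the optimal $\lambda_0$, and we leave open whether the solutions of Theorem \ref{T1} are global for strong coupling.

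The difficulty in the proof is that each dyadic block of $u_0$ contributes an amount of order one, in $L^2$, to the first Picard iterate. So the decomposition into a random linear wave and a remainder, introduced in \cite{B3}, does not give a remainder of finite charge. Instead of the random averaging operators of \cite{DNY1,DNY2} we use the following approach. Write $n$ as a free wave plus a smoother potential $w$, solve the \emph{linear} equation \eqref{S}, and regard $|u|^2$ as a function of $w$. The contribution of $P_Nu_0$ to this function is bounded in $C^2$ with a very small power loss in $N$. For each fixed $w$ it is a Gaussian quadratic form, and its low frequencies gain a power of $N$. The probability that this gain fails is small enough for a union bound over a fine net of potentials. We obtain a Lipschitz map defined for \emph{all} $w$ at once. In particular $w$ may depend on the data in any way, so the singular shift causes no difficulty.

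The gain in the mean rests on unitarity, as do the cancellations in \cite{B4,DNY2}. Here it has to be obtained in the presence of a potential of regularity $-\frac12-$. The use of random operator norms follows \cite{B3,DNY3,S1}, and the a priori bound for large times is Bourgain's invariant measure argument \cite{B1}.

We use the following notation. The map $(u,n,\partial_tn)\mapsto(\bar u,n,-\partial_tn)$ reverses time and preserves all our measures, so we work on $J=[0,T]$. Fix a real $\chi\in C_0^\infty(\R)$ equal to $1$ on $[0,\max(T,1)]$. Put
$$
\delta=0.01,\qquad r_0=0.42,\qquad r=0.45,\qquad b=\tfrac12+\eps,\qquad b'=\tfrac12-2\eps ,
$$
where $\eps>0$ is a sufficiently small absolute constant. We write $N^{a+}$ for $N^{a+C\eps}$ with $C$ independent of $\eps$. Other constants may depend on $\eps$, $\lambda$ and $\max(T,1)$. The Bourgain spaces $X^{0,\beta}$ have the norm $\|\jb{\tau+|k|^2}^\beta\widehat u\|_{L^2_\tau\ell^2_k}$, and
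$$
X=X^{0,b},\qquad Y=X^{0,-b'}.
$$
The spaces $X_{a,\ell}$ and $Y_{a,\ell}$ carry the additional weight $\jb{k-\ell}^a$. We always assume $|a|\le\delta$, and all estimates are uniform in $\ell\in\Z^3$. The isotropic Sobolev space on $\R\times\T^3$ is denoted by $\HH^\beta$. Finally, $P_*$ removes the spatial mean, and $v$ is \emph{mean-free} if $P_*v=v$.

\section{Bilinear estimates}

Let $A$ be a large parameter. As in \cite{DNY2}, a statement holds \emph{$A$-certainly} if it holds outside an event of probability $\lesssim e^{-A^c}$, for some fixed $c>0$. This event must be the same for all indices and test functions in the statement.

We use two probabilistic inequalities. If $F$ is a Hilbert space valued polynomial of degree at most two in Gaussian variables, hypercontractivity gives
\begin{equation}\label{hyper}
\mathbb P\big(\|F\|>t\,(\E\|F\|^2)^{1/2}\big)\lesssim e^{-ct}.
\end{equation}
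If $B_j$ are $d_1\times d_2$ matrices with $\|\sum B_jB_j^*\|\le\varsigma^2$ and $\|\sum B_j^*B_j\|\le\varsigma^2$, then by \cite[Theorem 1.5]{Tr}
\begin{equation}\label{tropp}
\mathbb P\Big(\Big\|\sum g_jB_j\Big\|>t\varsigma\Big)\le2(d_1+d_2)e^{-t^2/4}.
\end{equation}
In this section they are applied, at dyadic scales $N$ and $L$, to polynomially many events with $t\ge A(NL)^\eps$. The exceptional probabilities can therefore be summed.

Let $\varphi$ be the free Klein--Gordon wave with data $P_*(\varphi_0,\varphi_1)$. Then
$$
\varphi=\sqrt2\,\mathrm{Re}\sum_{q\ne0}\frac{\gamma_q}{\jb q}e^{i(q\cdot x+\jb qt)},
$$
where the $\gamma_q=(h_q-ih_q')/\sqrt2$ are independent standard complex Gaussians. We have $|g_k|+|\gamma_k|\le A\jb k^\eps$ $A$-certainly. Put
$$
\varphi_L=\chi P_L\varphi,\qquad \psi_N=\chi e^{it\Delta}P_Nu_0,\qquad \ee_k=\chi e^{it\Delta}e_k ,
$$
and write $\psi_{\le N}=\sum_{M\le N}\psi_M$, with the same convention for other dyadic sequences.

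\begin{lemma}\label{count}
(a) For $k\in\Z^3$, $\beta\in\R$ and either sign, the set
$$
\big\{q\in\Z^3:|q|\le L,\ \big||k+q|^2\pm\jb q-\beta\big|\le1\big\}
$$
has $O(L^{5/3})$ elements. It has $O(L^{2/3})$ elements if $|k|\ge C_*L^4$, where $C_*$ is an absolute constant.

(b) Let $q\ne0$ and let $d(q)$ be the greatest common divisor of its coordinates. Uniformly in $\beta$, the sum $\sum_{|k|\le N}\jb{2k\cdot q+\beta}^{-2b'}$ is $O(N^{2+})$. It is $O(N^{2+}d(q)/|q|)$ if $|q|\le8N$. Moreover $\sum_{0<|q|\le L}d(q)\lesssim L^3$.
\end{lemma}

\begin{proof}
(a) The Hessian of $F(q)=|k+q|^2\pm\jb q$ is at least the identity. Consider the points of our set in one residue class modulo $4$. If one of them were a convex combination $q=\sum t_iq_i$ of the others, then
$$
F(q)\le\sum t_iF(q_i)-\tfrac12\sum t_i|q_i-q|^2\le\beta-7,
$$
which is impossible. By Jarn\'\i k's theorem \cite{J}, a convex lattice polygon in a square of side $O(L)$ has $O(L^{2/3})$ vertices. Every plane projects injectively onto a coordinate plane, so every plane contains $O(L^{2/3})$ points of our set. Slicing gives the first bound.

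If the set contains four points $q_0,\dots,q_3$ which are not coplanar, then $|k\cdot(q_i-q_0)|\lesssim L^2$ for $i=1,2,3$, and Cramer's rule gives $|k|\lesssim L^4$. This proves the second bound.

(b) For the first bound, sum first in a coordinate $k_i$ with $q_i\ne0$. For the second, the planar lattice $q^\perp\cap\Z^3$ has covolume $|q|/d(q)$ and is $1$-separated. Hence each of the $O(N^2)$ possible values of $k\cdot q$ is taken $O(N^2d(q)/|q|+N)$ times. The last bound follows from $\sum_{d\le L}d(L/d)^3\lesssim L^3$.
\end{proof}

We record three elementary reductions.

\smallskip
\noindent(R1) Every $u\in X$ can be written as $\int e^{it\beta}e^{it\Delta}f_\beta\,d\beta$ with $\int\|f_\beta\|_{L^2}d\beta\lesssim\|u\|_X$.\\
(R2) $\|F\|_Y\le\|F\|_{X^{0,-b}}^{1-\vartheta}\|F\|_{L^2}^\vartheta$ with $\vartheta=3\eps/b$. Thus a bound in $X^{0,-b}$ and a crude polynomial bound in $L^2$ give a bound in $Y$ with a loss $(NL)^{0+}$.\\
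(R3) If an operator changes spatial frequencies by $O(L)$, its norm from $X_{a,\ell}$ to $Y_{a,\ell}$ is at most $CL^{|a|}$ times its norm from $X$ to $Y$. This follows by decomposing $\Z^3$ into cubes of side $L$.

\begin{prop}\label{bil}
We have
\begin{equation}\label{b1}
\|vu\|_{Y_{a,\ell}}\lesssim\|v\|_{\HH^{r_0}}\|u\|_{X_{a,\ell}}.
\end{equation}
Moreover, $A$-certainly,
\begin{align}
\|v\psi_N\|_Y&\lesssim AN^{0+}\|v\|_{\HH^{r_0}}\quad\text{for mean-free }v,\label{b2}\\
\|\varphi_Lu\|_{Y_{a,\ell}}&\lesssim AL^{-1/10}\|u\|_{X_{a,\ell}}.\label{b3}
\end{align}
\end{prop}

\begin{proof}
{\bf Proof of \eqref{b1}.} Let $\widehat v$ be supported in $|(\tau,q)|\le L$. The Strichartz estimate of Bourgain and Demeter \cite[Theorem 2.4]{BD} states that
$$
\|e^{it\Delta}\Pi_Lf\|_{L^{10/3}([0,1]\times\T^3)}\lesssim L^\eps\|f\|_{L^2}.
$$
By Galilean invariance, (R1) and summation over unit time intervals, we get $\|u\|_{L^{10/3}}\lesssim L^\eps\|u\|_X$ whenever the spatial frequencies of $u$ lie in a cube of side $L$. Bernstein's inequality gives $\|v\|_{L^{5/2}}\lesssim L^{2/5}\|v\|_{L^2}$. By H\"older's inequality and almost orthogonality of the cubes,
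$$
\|vu\|_{X^{0,-b}}\lesssim L^{\frac25+}\|v\|_{L^2}\|u\|_X .
$$
Apply (R2) with $\|v\|_{L^\infty}\lesssim L^2\|v\|_{L^2}$, and then (R3). We can sum over dyadic $L$ because $\frac25+\delta<r_0$.

{\bf Proof of \eqref{b2}.} The coefficient of $e^{i(q\cdot x+jt)}$ in $e^{it\Delta}P_Nu_0\cdot\overline{e^{it\Delta}f}$ is
$$
a(q,j)=\sum_{k\in S_N,\ |k-q|^2-|k|^2=j}\frac{g_k}{\jb k}\overline{\widehat f(k-q)}.
$$
Restrict to $0<|q|\le L$ and $|j-j_0|\le L$. The map from the conjugate Fourier coefficients of $f$ to $a$ is a matrix $\sum g_kB_k$. Each $B_k$ has at most one nonzero entry in each row and column, so $\sum B_kB_k^*$ and $\sum B_k^*B_k$ are diagonal.

For a fixed row $(q,j)$ the contributing $k$ lie in a plane, and there are $O(N^2)$ of them. For a fixed column, $|k|^2$ lies in an interval of length $2L$, which leaves $O(\min(N^3,N^2+NL))=O(N^2L^{1/2})$ values of $k$. Thus \eqref{tropp} applies with $\varsigma\sim L^{1/4}$. The size of the matrix and the number of relevant $j_0\in\Z$ are polynomial in $NL$. So $A$-certainly
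$$
\sup_{j_0}\sum_{0<|q|\le L,\ |j-j_0|\le L}|a(q,j)|^2\lesssim A^2N^{0+}L^{\frac12+}\|f\|_{L^2}^2 .
$$
Let $v$ be mean-free with Fourier support in $|(\tau,q)|\le L$. Plancherel's theorem, the rapid decay of $\widehat\chi$ and (R1) give
$$
\|v\psi_N\|_{X^{0,-b}}\lesssim AN^{0+}L^{\frac14+}\|v\|_{L^2}.
$$
Now use (R2) with $\|\psi_N\|_{L^\infty}\lesssim AN^3$, and sum over $L$.

{\bf Proof of \eqref{b3}.} We have $\|\varphi_L\|_{L^\infty}\lesssim AL^3$. By (R1)--(R3) it suffices to bound by $AL^{-\frac16+}$, uniformly in $\beta\in\R$, the norm on $\ell^2(\Z^3)$ of the matrix
$$
B^\beta(k',k)=\one_{S_L}(q)\frac{\gamma_q}{\jb q}\,\widehat\chi\big(\beta-\jb q-|k'|^2+|k|^2\big),\qquad q=k'-k\ne0 .
$$
The conjugate half of $\varphi$ leads to the adjoint matrices. Lemma \ref{count}(a) applies to the sum over $q$ both for fixed $k$ and for fixed $k'$.

{\bf Case 1:} $|k|>2C_*L^4$. Schur's test bounds this part of the matrix by $CAL^{-1+\eps}L^{2/3}$.

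{\bf Case 2:} $|k|\le2C_*L^4$. This part is a Gaussian series $\sum\gamma_qB_q$ of matrices of size $O(L^{12})$. The matrices $\sum B_qB_q^*$ and $\sum B_q^*B_q$ are diagonal with entries $O(L^{-2}L^{5/3})$. So \eqref{tropp} gives the desired bound for all $\beta\in L^{-4}\Z$ with $|\beta|\le CL^5$. Intermediate values of $\beta$ are covered by $\|\partial_\beta B^\beta\|\lesssim AL^3$. For $|\beta|>CL^5$ all entries are $O(AL^{-10})$, and Schur's test applies again.
\end{proof}

By duality, \eqref{b1} and \eqref{b2} imply
\begin{equation}\label{dual}
\|\one_Ju\overline{u'}\|_{\HH^{-r_0}}\lesssim\|u\|_X\|u'\|_X,\qquad
\|\one_JP_*(\psi_N\bar u)\|_{\HH^{-r_0}}\lesssim AN^{0+}\|u\|_X .
\end{equation}
Here and below we use that multiplication by the characteristic function of a time interval is uniformly bounded on $\HH^\beta$ and $X^{0,\beta}$ for $|\beta|<\frac12$.

For a family $z=(z_k)_{k\in S_N}$ define
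$$
[z]_{X,a}=\Big(N^{-2}\sum_{k\in S_N}\|z_k\|_{X_{a,k}}^2\Big)^{1/2},\qquad [z]_X=[z]_{X,0},
$$
and similarly for $Y$. The weight for $z_k$ is centered at $k$.

\begin{prop}\label{HS}
For mean-free $v$,
\begin{equation}\label{h1}
[v\ee]_Y+N^{-1}\|v\Pi_N\|_{HS(X,Y)}\lesssim N^{0+}\|v\|_{L^2},
\end{equation}
where $HS$ is the Hilbert--Schmidt norm. Moreover, $A$-certainly,
\begin{gather}
[\varphi_L\ee]_Y+\|\varphi_L\psi_N\|_Y\lesssim A^2(NL)^{0+}\min(1,N/L)^{1/2},\label{h2}\\
\sum_L\|\varphi_L\psi_N\|_{Y_{-\delta,0}}\lesssim A^2N^{-\delta/7},\qquad
\|v\psi_N\|_{Y_{-\delta,0}}\lesssim AN^{-\delta/7}\|v\|_{\HH^r}.\label{h3}
\end{gather}
\end{prop}

\begin{proof}
Up to a constant, the squared Hilbert--Schmidt norm is
$$
\sum_{q\ne0}\iint|\widehat v(\tau,q)|^2\jb\beta^{-2b}\sum_{|k|\le N}\jb{\tau+\beta+2k\cdot q+|q|^2}^{-2b'}d\tau\,d\beta .
$$
The quantity $N^2[v\ee]_Y^2$ is bounded by the same expression with $\chi v$ in place of $v$, with $\beta=0$, and without the integral in $\beta$. So Lemma \ref{count}(b) gives \eqref{h1}. In the same way
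$$
[\varphi_L\ee]_Y^2\lesssim A^2N^{-2}L^{-2+}\sum_\pm\sum_{0\ne q\in S_L}\sum_{|k|\le N}\jb{2k\cdot q+|q|^2\pm\jb q}^{-2b'} .
$$
For $L\le8N$ the sum is $O(N^{2+}L^2)$ by Lemma \ref{count}(b). For $L>8N$ the bracket is comparable to $L^2$, and the sum is $O(N^3L^{1+})$. This proves the first bound in \eqref{h2}. Conditionally on $\varphi$, the function $\varphi_L\psi_N$ is a Gaussian vector in $Y$ with second moment $\lesssim[\varphi_L\ee]_Y^2$. So the second bound follows from \eqref{hyper}.

In \eqref{h3} we may assume that $N$ is large. Output frequencies above $N^{1/6}$ gain $N^{-\delta/6}$ from the weight, and we use \eqref{h2} and \eqref{b2}. For the remaining outputs only spatial frequencies $\sim N$ of $\varphi$ and $v$ contribute. For $v$ this gains $N^{r_0-r}$ in \eqref{b2}. For $\varphi$ we use \eqref{hyper} and
$$
\E\|\Pi_{N^{1/6}}(\varphi_L\psi_N)\|_{L^2}^2\lesssim N^{1/2}N^3N^{-4}=N^{-1/2}.\qedhere
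$$
\end{proof}

For the Klein--Gordon component we use the space
$$
E_t=C^0([0,t],H^{1-r})\cap C^1([0,t],H^{-r}),\qquad
\|w\|_{E_t}=\sup_{[0,t]}\big(\|w\|_{H^{1-r}}^2+\|\partial_tw\|_{H^{-r}}^2\big)^{1/2}.
$$
Let $\mathcal KF$ be the solution of $\partial_t^2w+(1-\Delta)w=P_*F$ with zero data.

\begin{lemma}\label{wave}
For intervals $I\subset[0,t]\subset J$,
\begin{equation}\label{w1}
\|\mathcal KF\|_{E_T}\lesssim\|\one_JP_*F\|_{\HH^{-r}},\qquad \|\one_Iw\|_{\HH^r}\lesssim|I|^{1/20}\|w\|_{E_t}.
\end{equation}
Moreover, $A$-certainly,
\begin{equation}\label{w2}
\big\|\mathcal K(|\psi_{\le N}|^2-|\psi_{\le N/2}|^2)\big\|_{E_T}\lesssim A^2N^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
The norm of $\mathcal KF$ is comparable to
$$
\max_\pm\sup_{t\in J}\Big\|\int_0^te^{\pm it'\jb\nabla}P_*F\,dt'\Big\|_{H^{-r}}.
$$
Since $r<\frac12$, taking Fourier transforms gives $\|\one_Ie^{\pm it\jb\nabla}f\|_{\HH^r}\lesssim|I|^{\frac12-r}\|f\|_{H^r}$. The first estimate, and continuity in $t$, follow by duality.

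By interpolation, $w$ is H\"older continuous of order $1-r>\frac12$ with values in $L^2$. Hence $F=\one_Iw$ satisfies $\|F(\cdot+h)-F\|_{L^2_{t,x}}^2\lesssim\min(|h|,|I|)\|w\|_{E_t}^2$. Integration against $|h|^{-1-2r}dh$ controls the time derivatives in the second estimate. The space derivatives are controlled because $r<1-r$.

The variables $g_k\bar g_{k'}$, $k\ne k'$, are orthonormal. So for fixed $t$ the second moment of the integral belonging to \eqref{w2} is at most a constant times
$$
\sum_{k\in S_N,\ |k'|\le N,\ q=k-k'\ne0}\jb q^{-2r}\jb k^{-2}\jb{k'}^{-2}\jb{|k|^2-|k'|^2\pm\jb q}^{-2}.
$$
The terms with $|k'|\le N/4$ contribute $O(N^{-2})$. By Lemma \ref{count}(b) the others contribute $\lesssim N^{-2+}\sum_{|q|\le2N}d(q)|q|^{-1-2r}\lesssim N^{-2r+}$. Apply \eqref{hyper} on a time grid of mesh $N^{-10}$. Between the grid points use that the integrand is $O(A^2N^6)$.
\end{proof}

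\section{The density as a function of the potential}

Let $\mathcal B_A$ be the set of real, mean-free $w$ supported in $J\times\T^3$ with $\|w\|_{\HH^r}\le A$. To treat two approximations at once, let $\alpha=(R,R')$ be one of $(M,\infty)$, $(\infty,M)$ with $M$ dyadic, or $\infty:=(\infty,\infty)$. Put $|\alpha|=\min(R,R')$ and
$$
Vu=V_w^\alpha u=\lambda\one_J\Pi_R\Big(\Big(\sum_{L\le R'}\varphi_L+w\Big)\Pi_Ru\Big),\qquad w\in\mathcal B_{2A}.
$$
Let $\Omega_\varphi$ be the event on which $|\gamma_q|\le A\jb q^\eps$ and \eqref{b3} hold. It depends only on $\varphi$, and on it the first bound in \eqref{h2} holds too. We work on $\Omega_\varphi$, where $V:X_{a,\ell}\to Y_{a,\ell}$ has norm $O(A)$.

Put $\mathcal IF=-i\chi\int_0^te^{i(t-t')\Delta}F\,dt'$. The standard linear estimates (see \cite{GTV}) give
$$
\|\mathcal I\one_IF\|_{X_{a,\ell}}\lesssim|I|^\eps\|F\|_{Y_{a,\ell}}\qquad\text{for intervals }I\subset J.
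$$
Partition $J$ into intervals of length at most $A^{-2/\eps}$. With respect to this partition $V\mathcal I$ is block triangular, and its diagonal blocks have norm at most $\frac12$. Hence $1-V\mathcal I$ is invertible on the elements of $Y_{a,\ell}$ supported in $J$. The inverse has norm at most some $\Lambda_0(T,A)$, and we can take $\Lambda_0=2$ if $T\le A^{-2/\eps}$. From now on $\Lambda$ denotes any quantity of the form $C(A\Lambda_0)^C$.

Let $\mathcal J=\mathcal I(1-V\mathcal I)^{-1}$. Then
$$
Uf=U_w^\alpha f=(1+\mathcal JV)\chi e^{it\Delta}f
$$
solves $i\partial_tu+\Delta u=Vu$ on $J$ with $u(0)=f$. Its restriction to $[0,t]$ depends only on the restriction of $w$ to $[0,t]$. For two potentials $V,V'$ we have
\begin{equation}\label{res}
\|\mathcal J\|_{Y_{a,\ell}\to X_{a,\ell}}\le\Lambda,\qquad U-U'=\mathcal J(V-V')U'.
\end{equation}
For $N\le|\alpha|$ define
$$
y_N^\alpha(w)=U_w^\alpha P_Nu_0-\psi_N,\qquad \Gamma_N^\alpha(w)=\mathcal K\,|U_w^\alpha\Pi_Nu_0|^2 .
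$$
The following theorem is the main estimate of the paper.

\begin{theorem}\label{main}
There is an absolute constant $\kappa>0$ such that $A$-certainly there is a map $\Gamma:\mathcal B_A\to E_T$ with
\begin{gather*}
\|\Gamma(w)\|_{E_T}\le\Lambda,\qquad\|\Gamma(w)-\Gamma(w')\|_{E_T}\le\Lambda\|w-w'\|_{\HH^r},\\
\|\Gamma_N^\alpha(w)-\Gamma(w)\|_{E_T}\le\Lambda N^{-\kappa}
\end{gather*}
for all $w,w'\in\mathcal B_A$, all $\alpha$ and all $N\le|\alpha|$. Moreover, as $N\to\infty$, $y^\alpha_{\le N}(w)$ converges in $X_{-\delta,0}$ to a continuous function of $w$, uniformly for $w\in\mathcal B_A$ and $|\alpha|\ge N$.
\end{theorem}

We first estimate the low frequencies of the mean density. Put $\kappa_1=10^{-7}$.

\begin{prop}\label{mean}
Let $\zeta=\one_Je^{-i(\tau t+q_0\cdot x)}$, where $q_0\ne0$ and $|(\tau,q_0)|\le N^{\kappa_1}$. On $\Omega_\varphi$ we have, for all $w\in\mathcal B_{2A}$ and $|\alpha|\ge N$,
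$$
\Big|\sum_{k\in S_N}\jb k^{-2}\iint\zeta\,|Ue_k|^2\,dx\,dt\Big|\le\Lambda N^{-4\kappa_1}.
$$
\end{prop}

\begin{proof}
We may assume that $N$ is large. Let $L=N^{1/100}$. Split $w=w^{lo}+w^{hi}$ at space-time frequency $L$, and split $\sum_{L'\le R'}\varphi_{L'}=\varphi^{lo}+\varphi^{hi}$ according to $L'\le L$ or $L'>L$. Let $V^{lo}$ and $U^{lo}$ belong to the potential $\varphi^{lo}+w^{lo}$. They obey the same bounds as $V$ and $U$. Denote the sum in the proposition by $\mathcal T$, and the same sum with $U^{lo}$ by $\mathcal T^{lo}$.

{\bf Step 1: Removal of the rough part of the potential.} Write $Ue_k=\ee_k+p_k$ and $U^{lo}e_k=\ee_k+p_k^{lo}$. By \eqref{h1}, \eqref{h2} and \eqref{res},
$$
[p]_X+[p^{lo}]_X\le\Lambda N^{0+}.
$$
Also by \eqref{res}, $Ue_k-U^{lo}e_k=z_k+z_k'$, where
$$
z_k=\lambda\mathcal J\one_J\Pi_R(\varphi^{hi}\ee_k),\qquad
z_k'=\lambda\mathcal J\one_J\Pi_R(w^{hi}\ee_k)+\mathcal J(V-V^{lo})p_k^{lo}.
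$$
By Proposition \ref{bil}, $\|V-V^{lo}\|_{X\to Y}\lesssim AL^{-\delta}$. Together with \eqref{h1} this gives $[z']_X\le\Lambda N^{0+}L^{-\delta}$.

There is no such gain for $[z]_X$, but $z$ is small in two weaker senses. First, the frequencies of $\varphi_{L'}\ee_k$ have distance $\sim L'$ from $k$. Summing \eqref{h2} over $L'>L$ we get
\begin{equation}\label{zw}
[z]_{X,-\delta}\le\Lambda N^{0+}L^{-\delta},\qquad[z]_{X,\delta}\le\Lambda N^{\delta+}.
\end{equation}
Second, by \eqref{b3} the linear map $e_k\mapsto z_k$ has norm at most $\Lambda L^{-\delta}$ from $L^2$ to $X$.

Choose a dyadic $N'\sim NL^{\delta/2}$ with $N'\ge2N$. Composing this linear map with the Hilbert--Schmidt operator $\zeta\Pi_{N'}$ from \eqref{h1}, we obtain
$$
[\zeta\Pi_{N'}z]_Y\le\Lambda N^{-1}N'^{\,1+}L^{-\delta}\le\Lambda N^{0+}L^{-\delta/2}.
$$
The second bound in \eqref{zw} gives $[(1-\Pi_{N'})z]_X\le\Lambda N^{0+}L^{-\delta^2/2}$. Since $\zeta$ is bounded, it follows that $[\zeta z]_Y\le\Lambda N^{0+}L^{-\delta^2/2}$. By the Cauchy--Schwarz inequality,
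\begin{align*}
&N^{-2}\sum_{k\in S_N}\Big|\iint\zeta(z_k+z_k')\overline{(\ee_k+p_k)}\Big|\\
&\qquad\lesssim[z]_{X,-\delta}[\bar\zeta\ee]_{Y,\delta}+[\zeta z]_Y[p]_X+[z']_X\big([\bar\zeta\ee]_Y+[p]_X\big).
\end{align*}
By \eqref{h1}, $[\bar\zeta\ee]_{Y,\delta}\lesssim N^{0+}\jb{q_0}^\delta\lesssim N^{0+}L^{\delta/2}$. The same estimates hold with $\bar\zeta$ and $p^{lo}$ in place of $\zeta$ and $p$. Therefore
$$
|\mathcal T-\mathcal T^{lo}|\le\Lambda N^{0+}L^{-\delta^2/2}=\Lambda N^{-5\kappa_1+}.
$$

{\bf Step 2: A commutator identity.} On $J$ we have $\varphi^{lo}+w^{lo}=\sum_{0<|q|\le L}a_q(t)e_q$ with
$$
\sum_q\|a_q\|_{C^1(J)}\lesssim B:=AL^5 .
$$
Thus $V^{lo}(t)$ is bounded and self-adjoint on $L^2$. Let $\mathcal U(t,t')$ be the unitary propagator of $-\Delta+V^{lo}(t)$. Let $f$ be the finite rank Fourier multiplier with symbol $f(k)=\one_{S_N}(k)\jb k^{-2}$. Since $f$ commutes with $\Delta$,
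$$
\mathcal U(t,0)f\,\mathcal U(0,t)=f-i\int_0^t\mathcal U(t,t')[V^{lo}(t'),f]\,\mathcal U(t',t)\,dt'.
$$
Multiply by $\zeta(t)$, take the trace and integrate over $J$. The term $\mathrm{Tr}(\zeta(t)f)$ vanishes because $q_0\ne0$. Hence
$$
\mathcal T^{lo}=-i\int_J\mathrm{Tr}\big(\mathcal Z(t')[V^{lo}(t'),f]\big)dt',\qquad
\mathcal Z(t')=\int_{t'}^T\mathcal U(t',t)\zeta(t)\,\mathcal U(t,t')\,dt .
$$
Computing the commutator in the basis $e_k$ gives
\begin{equation}\label{tr}
|\mathcal T^{lo}|\lesssim B\sup_{t'\in J}\ \max_{|q|\le L}\ \sum_k|f(k)-f(k-q)|\,\|\mathcal Z(t')e_k\|_{L^2}.
\end{equation}

{\bf Step 3: Most frequencies are nonresonant.} Call $k$ good if $|k\cdot q|\ge N^{1/2}$ for all $0<|q|\le L$, and bad otherwise. For good $k$ and such $q$ we have $||k+q|^2-|k|^2|\ge N^{1/2}$. The derivative in $t$ of $\mathcal U(t',t)e^{-it|k+q|^2}e_{k+q}$ has norm $O(B)$. So one integration by parts gives, for $a\in C^1(J)$ and $t',t''\in J$,
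$$
\Big\|\int_{t'}^{t''}a(t)e^{-it|k|^2}\mathcal U(t',t)e_{k+q}\,dt\Big\|_{L^2}\lesssim BN^{-1/2}\|a\|_{C^1}.
$$
Inserted into Duhamel's formula, this shows that
$$
\mathcal U(t,t')e_k=e^{-i(t-t')|k|^2}e_k+O_{L^2}(B^2N^{-1/2}).
$$
A second application, with $q=-q_0$ and $a=e^{-i\tau t}$, gives $\|\mathcal Z(t')e_k\|_{L^2}\lesssim B^2N^{-1/2}$ for good $k$. For bad $k$ we use $\|\mathcal Z(t')\|\le T$.

The difference $f(k)-f(k-q)$ vanishes unless $|k|\sim N$. It is $O(N^{-2})$ within distance $L$ of the spheres of radii $N/2$ and $N$, and $O(LN^{-3})$ elsewhere. So the sum of its absolute values is $O(L)$. The bad $k$ lie in $O(L^3)$ slabs of width at most $2N^{1/2}$. Each slab contains $O(N^{5/2})$ lattice points with $|k|\sim N$, and $O(LN^{3/2})$ of these are within distance $L$ of the two spheres. So the sum over the bad $k$ is $O(L^4N^{-1/2})$. Now \eqref{tr} yields
$$
|\mathcal T^{lo}|\lesssim(B^3L+BL^4)N^{-1/2}\lesssim A^3N^{-1/3}.\qedhere
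$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Except in Step 3, we assume that all estimates of Section 2 hold.

{\bf Step 1: Bounds with a small loss.} We have $y_N=\mathcal JV\psi_N$. By \eqref{b2}, \eqref{h2} and \eqref{h3},
\begin{equation}\label{yN}
\|y_N\|_X\le\Lambda N^{0+},\qquad\|y_N\|_{X_{-\delta,0}}\le\Lambda N^{-\delta/7}.
\end{equation}
Let $v$ be real, mean-free and supported in $J$, and put $\dot V=\lambda\Pi_Rv\Pi_R$. By \eqref{res}, the derivatives of $y_N$ with respect to $w$ in the direction $v$ are
$$
\partial_v^jy_N=j!\,(\mathcal J\dot V)^j(\psi_N+y_N),\qquad j=1,2 .
$$
By \eqref{b1} and \eqref{b2} their norms in $X$ are at most $\Lambda N^{0+}\|v\|_{\HH^{r_0}}^j$. Put
$$
Q_N^\alpha=\one_JP_*\big(2\,\mathrm{Re}(\psi_{\le N}\overline{y^\alpha_{\le N}})+|y^\alpha_{\le N}|^2\big),\qquad D_N^\alpha=Q_N^\alpha-Q_{N/2}^\alpha ,
$$
with $Q^\alpha_{1/2}=0$. Then $\Gamma_N^\alpha=\mathcal K|\psi_{\le N}|^2+\mathcal KQ_N^\alpha$. By \eqref{dual},
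\begin{equation}\label{C2}
\|\partial_v^jD_N^\alpha(w)\|_{\HH^{-r_0}}\le\Lambda N^{0+}\|v\|_{\HH^{r_0}}^j,\qquad j=0,1,2,\quad w\in\mathcal B_{2A}.
\end{equation}

{\bf Step 2: Dependence on $\alpha$.} By Proposition \ref{bil}, $V^\alpha-V^\infty$ has norm $O(A|\alpha|^{-\delta})$ from $X_{\delta,0}$ to $Y$. Also $\|U^\infty\Pi_Nu_0\|_{X_{\delta,0}}\le\Lambda N$. So \eqref{res} and \eqref{dual} give
\begin{equation}\label{alpha}
\|y_{\le N}^\alpha-y_{\le N}^\infty\|_X+\|Q_N^\alpha-Q_N^\infty\|_{\HH^{-r}}\le\Lambda N^2|\alpha|^{-\delta}.
\end{equation}
This is at most $\Lambda N^{-1}$ if $|\alpha|\ge N^{300}$.

{\bf Step 3: A fixed potential.} Fix $\alpha$ and a deterministic $w\in\mathcal B_{2A}$, and condition on a realization of $\varphi$ in $\Omega_\varphi$. Then $U$ does not depend on the $g_k$. With $\zeta$ as in Proposition \ref{mean},
$$
\widehat{D_N^\alpha}(\tau,q_0)=\sum_{k,k'}\frac{g_k\bar g_{k'}}{\jb k\jb{k'}}H_{kk'},\qquad
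H_{kk'}=\iint\zeta\big(Ue_k\overline{Ue_{k'}}-\ee_k\overline{\ee_{k'}}\big).
$$
The sum runs over $|k|,|k'|\le N$ with at least one index in $S_N$. Since $\iint\zeta|\ee_k|^2=0$, its mean is the quantity estimated in Proposition \ref{mean}. The matrix $(H_{kk'})$ has operator norm at most $\Lambda$, so its rows and columns have $\ell^2$ norm at most $\Lambda$. The variance is therefore
$$
\sum_{k,k'}\jb k^{-2}\jb{k'}^{-2}|H_{kk'}|^2\le\Lambda N^{-2}\sum_{|k|\le N}\jb k^{-2}\le\Lambda N^{-1}.
$$
The set $\mathcal O=\{|(\tau,q_0)|\le N^{\kappa_1}\}$ has measure $O(N^{4\kappa_1})$. Apply \eqref{hyper} in $L^2(\mathcal O)$ with $t=CAN^{1/4}$. We find that
\begin{equation}\label{low}
\|\widehat{D_N^\alpha(w)}\|_{L^2(\mathcal O)}\le\Lambda N^{2\kappa_1}(N^{-4\kappa_1}+N^{-1/4})\le\Lambda N^{-2\kappa_1}
\end{equation}
outside an event of conditional probability $\lesssim\exp(-AN^{1/4})$.

{\bf Step 4: All potentials.} For $0<\eta\le1$, the set $\mathcal B_{2A}$ contains a deterministic $A\eta$-net for the norm of $\HH^{r_0}$ with at most $\exp(C\eta^{-150})$ elements. To see this, extend its elements periodically in time, with period $\max(T,1)+2$. The Fourier modes above $C\eta^{-1/(r-r_0)}$ contribute at most a small multiple of $A\eta$. The other modes span a space of dimension $O(\eta^{-134})$, where the usual volume bound applies.

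Take $\eta=N^{-1/1000}$. Apply Step 3 to all points of the net, for $\alpha=\infty$ and for the $O(\log2N)$ values of $\alpha$ with $N\le|\alpha|<N^{300}$. The total exceptional probability is
$$
\lesssim\sum_N\log(2N)\exp(CN^{0.15}-AN^{1/4})\lesssim e^{-A/2}.
$$
By \eqref{C2} with $j=1$, estimate \eqref{low} extends from the net to all of $\mathcal B_{2A}$. By \eqref{alpha} it extends to all $|\alpha|\ge N$. For the frequencies outside $\mathcal O$ we use \eqref{C2} with $j=0$, and gain $N^{-(r-r_0)\kappa_1}$ in $\HH^{-r}$. With $\kappa_2=10^{-9}$ and $\eps$ small enough, we conclude that $A$-certainly
\begin{equation}\label{C0}
\sup_{|\alpha|\ge N}\ \sup_{w\in\mathcal B_{2A}}\|D_N^\alpha(w)\|_{\HH^{-r}}\le\Lambda N^{-2\kappa_2}\qquad\text{for all }N.
\end{equation}

{\bf Step 5: Conclusion.} Let $w\in\mathcal B_A$ and $v\in\mathcal B_1$. Taylor's formula for $D_N^\alpha(w+hv)$, together with \eqref{C2} and \eqref{C0}, gives for $h=N^{-\kappa_2}$
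$$
\|\partial_vD_N^\alpha(w)\|_{\HH^{-r}}\le\Lambda(h^{-1}N^{-2\kappa_2}+hN^{0+})\le\Lambda N^{-\kappa_2/2}.
$$
These bounds are summable in $N$. With Lemma \ref{wave} we see that $\Gamma=\lim\Gamma_N^\infty$ exists and is bounded and Lipschitz continuous as claimed. To compare $\Gamma$ with $\Gamma_N^\alpha$, let $N_0$ be the largest dyadic number not exceeding $N^{1/300}$. Use \eqref{alpha} at $N_0$, and use \eqref{C0} and \eqref{w2} for the scales above $N_0$. The statement on $y_{\le N}^\alpha$ follows in the same way from \eqref{alpha} and the second bound in \eqref{yN}.
\end{proof}

\section{Local well-posedness}

Besides the smooth approximations we use the Galerkin system
\begin{equation}\label{Gal}
i\partial_tu+\Delta u=\lambda\Pi_N(n\Pi_Nu),\qquad\partial_t^2n+(1-\Delta)n=-\lambda\rho_N(u).
\end{equation}
It is the product of a finite-dimensional Hamiltonian system and a free evolution. Conservation of $\|\Pi_Nu\|_{L^2}$ shows that it has a global flow $\Phi_N(t)$ on $\mathcal X$. The \emph{Galerkin approximations} are its solutions with data $\Theta_N(u_0,\varphi_0,\varphi_1)$. Whenever they are used, we take $(w_0,w_1)=(-\lambda G\rho(u_0),0)$.

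Let $(u_N,n_N)$ be a smooth or a Galerkin approximation, and put $\alpha=(R,R')=(\infty,N)$ or $(N,\infty)$, respectively. By conservation of charge, the spatial mean $\bar n_N$ of $n_N$ solves
\begin{equation}\label{zero}
\bar n_N''+\bar n_N=-\lambda m_N(u_0).
\end{equation}
Put $\theta_N=\lambda\int_0^t\bar n_N$ and $w_N=P_*n_N-\Pi_{R'}\varphi$. Uniqueness for the linear Schr\"odinger equation with a bounded potential shows that on every interval $[0,t]\subset J$
\begin{equation}\label{fixN}
e^{i\theta_N}\Pi_Ru_N=\psi_{\le N}+y^\alpha_{\le N}(\one_{[0,t]}w_N),\qquad
w_N=W_N-\lambda\Gamma_N^\alpha(\one_{[0,t]}w_N).
\end{equation}
Here $W_N$ is the free Klein--Gordon wave with data $P_*\Pi_N(w_0,w_1)$ in the smooth case and $P_*(-\lambda G\rho_N(u_0),0)$ in the Galerkin case. In both cases $W_N$ converges in $E_T$ to the free wave $W$ with data $P_*(w_0,w_1)$. The limiting equation is
\begin{equation}\label{fix}
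w=W-\lambda\Gamma(\one_Jw).
\end{equation}

Let $\Sigma$ be the event on which the limits following \eqref{conv} exist and, for every integer $T$, the conclusion of Theorem \ref{main} holds for all sufficiently large dyadic $A$. By the Borel--Cantelli lemma $\mu(\Sigma)=1$. On $\Sigma$ the map $\Gamma=\lim\Gamma_N^\infty$ is defined on $\bigcup_A\mathcal B_A$. It is causal: its values on $[0,t]$ depend only on $w|_{[0,t]}$, and not on $T$. So \eqref{fix} makes sense for every $T>0$ and all real, mean-free $w\in E_T$.

\begin{prop}\label{stab}
On $\Sigma$ the following holds for every $T>0$ and all $(w_0,w_1)$.

(a) Equation \eqref{fix} has at most one solution in $E_T$.

(b) It has a solution if, for one of the two approximations, a subsequence of $w_N$ is bounded in $E_T$.

(c) If it has a solution, then the approximations of either kind converge in $C^0(J,\mathcal X)$ to the same limit. This limit has the regularity stated in Theorem \ref{T1}.
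\end{prop}

\begin{proof}
Suppose that $w,w'$ have norm at most $K$ in $E_t$, $t\le T$, and solve \eqref{fix} on $[0,t]$ up to errors of norm at most $\eta$. Choose $A$ large compared with $K$, and put $d(t')=\|w-w'\|_{E_{t'}}$. Then $d(0)\le2\eta$. Causality, Theorem \ref{main} and \eqref{w1} give, for $t'+h\le t$,
$$
d(t'+h)\le2\eta+\Lambda\|\one_{[0,t'+h]}(w-w')\|_{\HH^r}\le2\eta+\Lambda d(t')+\Lambda h^{1/20}d(t'+h).
$$
Choose $h$ with $\Lambda h^{1/20}\le\frac12$ and iterate. This gives
\begin{equation}\label{gron}
\|w-w'\|_{E_t}\le C(T,A)\,\eta ,
\end{equation}
and proves (a).

By \eqref{fixN} and Theorem \ref{main}, as long as $\|w_N\|_{E_t}\le K$, the function $w_N$ solves \eqref{fix} up to an error at most $\|W_N-W\|_{E_T}+\Lambda N^{-\kappa}$. By \eqref{gron}, a bounded subsequence is a Cauchy sequence, and its limit solves \eqref{fix}. This proves (b).

For (c), let $w$ be the solution and let $K=\|w\|_{E_T}+1$. For large $N$, let $t_N\le T$ be maximal with $\|w_N-w\|_{E_{t_N}}\le1$. By \eqref{gron} this norm tends to zero. Hence $t_N=T$ for large $N$, and $w_N\to w$ in $E_T$. By \eqref{zero}, $\bar n_N$ and $\theta_N$ converge in $C^1(J)$. By Theorem \ref{main}, $y_{\le N}^\alpha(\one_Jw_N)$ converges in $X_{-\delta,0}\subset C^0(\R,H^{-\delta})$. Finally, $\psi_{\le N}$ and $\Pi_{R'}(\varphi,\partial_t\varphi)$ converge to the free waves, and $(1-\Pi_R)u_N=e^{it\Delta}(1-\Pi_R)u_0$ tends to zero, uniformly on $J$ in the norms of $\mathcal X$. Now (c) follows from \eqref{fixN}.
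\end{proof}

\begin{lemma}\label{short}
There is a constant $C_1$ such that for $T=A^{-C_1}$ the following holds $A$-certainly. For either approximation and every $N$ with $\|W_N\|_{E_T}\le A$, we have $\|w_N-W_N\|_{E_T}\le A^{C_1}$.
\end{lemma}

\begin{proof}
For $T\le A^{-2/\eps}$, Theorem \ref{main} gives $\|\lambda\Gamma_N^\alpha\|_{E_T}\le A^{C_0}$ on $\mathcal B_A$, where $C_0\ge1$ does not depend on $T$. Take $C_1=\max(2/\eps,20C_0)$. If $\|w_N\|_{E_t}\le3A^{C_0}$, then $\one_{[0,t]}w_N\in\mathcal B_A$ by \eqref{w1}. So \eqref{fixN} gives $\|w_N-W_N\|_{E_t}\le A^{C_0}$, and in particular $\|w_N\|_{E_t}\le2A^{C_0}$. The claim follows by continuity in $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Almost surely we are in $\Sigma$, and the conclusion of Lemma \ref{short} holds for all large dyadic $A$. Given $(w_0,w_1)$, choose such an $A$ which exceeds its norm. Then the $w_N$ are bounded in $E_T$ for $T=A^{-C_1}$, and Proposition \ref{stab} applies.
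\end{proof}

\section{Global well-posedness and invariance}

The following proof uses the variational method of \cite{BG,OOT,S2}, in a pathwise form similar to that of \cite{HS}.

\begin{proof}[Proof of Proposition \ref{measure}]
By Wick's formula, $\mathcal Q_N$ has components in the fourth and second Wiener chaos. Their kernels converge pointwise and are dominated by kernels whose squared norms are at most constant multiples of
$$
\sum_q\jb q^{-4}\Big(\sum_k\jb k^{-2}\jb{k+q}^{-2}\Big)^2
\quad\text{and}\quad
\sum_k\jb k^{-4}\Big(\sum_{k'}\jb{k-k'}^{-2}\jb{k'}^{-2}\Big)^2 .
$$
Both are finite by \eqref{conv}. So $\mathcal Q_N$ converges in $L^2(\mu)$, and $\mathcal F_N$ converges in probability to a finite limit $\mathcal F$. It remains to bound $\E e^{2\mathcal F_N}$.

Write $u=\Pi_Nu_0$. By Talagrand's transportation inequality \cite{Ta}, any law on the range of $\Pi_N$ is the law of $u+\vartheta$ in some coupling for which $\E\|\vartheta\|_{H^1}^2$ is at most its entropy relative to the law of $u$. Apply this to the law with density proportional to the bounded function $e^{2\mathcal F_N}$. We get
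\begin{equation}\label{var}
\log\E e^{2\mathcal F_N}\le\E\sup_{\vartheta=\Pi_N\vartheta}\big(2\mathcal F_N(u+\vartheta)-\|\vartheta\|_{H^1}^2\big).
\end{equation}
Put $a=\|\vartheta\|_{L^2}$, $\beta=\|\vartheta\|_{H^1}$ and
$$
Z=1+\|u\|_{C^{-3/5}}+\|G\rho_N(u)\|_{C^{3/4}}+\sum_{M\le N}\big|\|P_Mu\|_{L^2}^2-\E\|P_Mu\|_{L^2}^2\big| .
$$
All moments of $Z$ are bounded uniformly in $N$, because the $M$-th summand has second moment $O(M^{-1})$. The constants in the rest of this proof are absolute.

We have $\rho_N(u+\vartheta)=\rho_N(u)+2\,\mathrm{Re}(\bar u\vartheta)+|\vartheta|^2$. The standard product and Sobolev estimates give
$$
\|\bar u\vartheta\|_{H^{-2/3}}\lesssim Z\|\vartheta\|_{H^{2/3}}\le Za^{1/3}\beta^{2/3},\qquad
\||\vartheta|^2\|_{H^{-1}}^2\lesssim\|\vartheta\|_{L^{12/5}}^4\lesssim a^3\beta .
$$
Therefore, by Young's inequality,
\begin{align*}
\mathcal Q_N(u+\vartheta)-\mathcal Q_N(u)&\lesssim Z^2a^{1/3}\beta^{2/3}+Za^2+Z^2a^{2/3}\beta^{4/3}+a^3\beta\\
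&\lesssim a^6+\beta^2+Z^9 .
\end{align*}
For dyadic $M\ge Z$ we have $\|\Pi_Mu\|_{L^2}^2\lesssim M$ and $\|(1-\Pi_M)u\|_{H^{-1}}^2\lesssim M^{-1}$. Expanding $m_N(u+\vartheta)$ thus gives
$$
a^2\le|m_N(u+\vartheta)|+Z+CM^{1/2}a+CM^{-1/2}\beta .
$$
The choice $M\sim Z+\beta^{2/3}$ yields $a^6\lesssim|m_N(u+\vartheta)|^3+\beta^2+Z^3$. Hence, for small $|\lambda|$, the supremum in \eqref{var} is at most $\lambda^2\mathcal Q_N(u)+CZ^9$. Its expectation is bounded uniformly in $N$.
\end{proof}

From now on $|\lambda|\le\lambda_0$. By Proposition \ref{measure}, $\tilde\nu$ is equivalent to $\mu$, and $\tilde\nu_N\to\tilde\nu$ in total variation. Moreover $\tilde\nu_N(\Omega)\lesssim\mu(\Omega)^{1/2}$ for every event $\Omega$, uniformly in $N$.

The measure $\nu_N$ is invariant under $\Phi_N(t)$. Indeed, on the variables $\Pi_Nu$, $\Pi_{2N}n$, $\Pi_{2N}\partial_tn$ its Lebesgue density is proportional to
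$$
\exp\big(-H-\|\Pi_Nu\|_{L^2}^2-|m_N|^3\big),
$$
where $H$ is evaluated on these variables with $c_*=c_N$. Here Liouville's theorem and the conservation laws apply. The remaining variables are independent Gaussians whose law is preserved by the free evolution.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $T_0=A^{-C_1}$. For $x\in\mathcal X$ put
$$
\mathcal N_N(x)=\big\|\lambda\mathcal K|\Pi_Nu|^2\big\|_{E_{T_0}},
$$
where $u(t)$ is the first component of $\Phi_N(t)x$. For $x=\Theta_N(u_0,\varphi_0,\varphi_1)$ this equals $\|w_N-W_N\|_{E_{T_0}}$. By \eqref{hyper}, $\mu(\|W_N\|_{E_{T_0}}>A)\lesssim e^{-cA}$. So Lemma \ref{short} gives
$$
\nu_N(\mathcal N_N>A^{C_1})\lesssim e^{-A^c/2}
$$
uniformly in $N$.

Now fix $T\ge1$ and split the Duhamel integral into intervals of length $T_0$. The free Klein--Gordon flow is an isometry of $H^{1-r}\times H^{-r}$. Hence the Galerkin approximation with data $x$ satisfies
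$$
\|w_N-W_N\|_{E_T}\le\sum_{0\le j\le T/T_0}\mathcal N_N(\Phi_N(jT_0)x).
$$
By the invariance of $\nu_N$,
$$
\tilde\nu_N\big(\|w_N-W_N\|_{E_T}>2TA^{2C_1}\big)\lesssim TA^{C_1}e^{-A^c/2}.
$$
Convergence in total variation and Fatou's lemma give
$$
\tilde\nu\big(\liminf_N\|w_N\|_{E_T}=\infty\big)\lesssim TA^{C_1}e^{-A^c/2}.
$$
Let $A\to\infty$. Almost surely, for every integer $T$, a subsequence of the Galerkin $w_N$ is bounded in $E_T$. By Proposition \ref{stab}, the full sequences of Galerkin and of smooth approximations converge on $[0,T]$ to the same limit. The data $\Theta(u_0,\varphi_0,\varphi_1)$ of this limit have law $\nu$ under $\tilde\nu$, so the theorem follows.
\end{proof}

The products in the equation are measurable but not continuous functions on $\mathcal X$. The next lemma allows us to pass to the limit in them.

\begin{lemma}\label{lusin}
Let $x_N\to x$ in probability in a Polish space, and suppose that the laws of $x_N$ converge in total variation to a measure $\pi$. Let $F_N,F$ be Borel maps into a separable Banach space with $F_N\to F$ in $\pi$-measure. Then $x$ has law $\pi$, and $F_N(x_N)\to F(x)$ in probability.
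\end{lemma}

\begin{proof}
The first claim is clear. Convergence in total variation gives $F_N(x_N)-F(x_N)\to0$ in probability. Given $\eta>0$, choose a continuous $F'$ with $\pi(\|F-F'\|>\eta)<\eta$. Then $F'(x_N)\to F'(x)$ in probability. At each of $x_N$ and $x$, the difference $F-F'$ exceeds $\eta$ in norm with probability at most $\eta+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We work on the probability space $(\mathcal X,\tilde\nu)$. The maps $\Psi_N(t)=\Theta_N^{-1}\Phi_N(t)\Theta_N$ preserve $\tilde\nu_N$. So their laws under $\tilde\nu$ tend to $\tilde\nu$ in total variation. By the previous proof, $\Phi_N(t)\Theta_N\to\Phi(t)\Theta$ almost surely.

Lemma \ref{lusin}, applied to the first components, shows that $\rho(u(t))$ exists almost surely and that $\rho_N(u_N(t))\to\rho(u(t))$ in $H^{-2}$ in probability. In particular $m(u(t))=m(u_0)$. It also follows that
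$$
\Psi_N(t)\to\Psi(t):=\Theta^{-1}\Phi(t)\Theta\quad\text{in probability}.
$$
Thus $\Psi(t)$ preserves $\tilde\nu$, and $\Phi(t)$ preserves $\nu$. Applying the lemma to the identity $\Psi_N(t+t')=\Psi_N(t)\Psi_N(t')$ gives the group property.

Up to the factors $\pm\lambda$, the nonlinearity of \eqref{Gal}, composed with $\Theta_N$, is
$$
F_N(u,\varphi_0,\varphi_1)=\Big(\Pi_N\big((\varphi_0-\lambda G\rho_N(u))\Pi_Nu\big),\ \rho_N(u)\Big).
$$
The product $C^{3/4}\times C^{-3/5}\to H^{-2}$ is continuous. So, by the facts following \eqref{conv}, $F_N$ converges in $L^4(\mu,H^{-2}\times H^{-2})$ to $F=(nu,\rho(u))\circ\Theta$, with $nu$ as defined in the theorem. By Lemma \ref{lusin}, $F_N(\Psi_N(t))\to F(\Psi(t))$ in probability for every $t$.

By the invariance of $\tilde\nu_N$ and $\tilde\nu$, the norms of these functions in $L^2([-T,T],H^{-2}\times H^{-2})$ are bounded in probability. Hence the convergence holds in $L^1([-T,T],H^{-2}\times H^{-2})$, in probability. Passing to the limit in the integral form of \eqref{Gal} completes the proof.
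\end{proof}

\end{document}
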